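# Kobayashi isometries of strongly pseudoconvex and finite type domains are holomorphic or antiholomorphic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every map between equidimensional $C^2$ strongly pseudoconvex domains which preserves the Kobayashi or the Carathéodory distance is biholomorphic or anti-biholomorphic. This answers a question of Seshadri–Verma and Gaussier–Seshadri. The target may in fact be any bounded $C^2$ domain. The source may also be any bounded convex domain or, for the Kobayashi distance, any smoothly bounded pseudoconvex domain of finite type. In positive codimension the answer to the question is negative.

## 1. Introduction

Let $k_G,c_G$ be the Kobayashi and Carathéodory distances of a bounded domain $G$, and $\kappa_G,\gamma_G$ their infinitesimal forms. An *isometry* is a distance-preserving map. We assume neither smoothness nor surjectivity.

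Seshadri and Verma [SV] asked whether isometries must be holomorphic or antiholomorphic, and studied the question for strongly pseudoconvex domains. Some hypothesis is needed, as the map $(z,w)\mapsto(z,\bar w)$ of the bidisc shows. To my knowledge the best previous results are the following.

* For strongly pseudoconvex domains, an isometry that extends $C^1$ to the closure has CR or anti-CR boundary values [SV]. Kim and Krantz [KK] settled the case where one domain is the ball. For smooth boundaries, Capogna and Le Donne [CL] proved that the boundary map is conformal.
* The answer is positive for $C^3$ strongly convex domains (Gaussier–Seshadri [GS]) and for strictly convex domains (Antonakoudis [A], Edigarian [E1]).
* Recent work treats special spaces on which $k=c$: bounded symmetric domains [LW], the diamond and the symmetrized bidisc [E2], and certain two-dimensional Lempert manifolds [Ch, Gu].

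The strongly pseudoconvex case is recorded as open in [GS], "even in the equidimensional case". We prove more.

**Theorem A.** *Let $\Omega\subset\mathbb C^n$ be any bounded domain with $C^2$ boundary. Let $D\subset\mathbb C^n$ be a bounded domain which is*

* *(a) strongly pseudoconvex with $C^2$ boundary, or*
* *(b) convex, or*
* *(c) pseudoconvex with $C^\infty$ boundary of finite D'Angelo type.*

*Then every isometry $f:(D,k_D)\to(\Omega,k_\Omega)$ is biholomorphic or anti-biholomorphic. In cases (a) and (b) the same holds for the Carathéodory distance.*

Case (c) includes all bounded pseudoconvex domains with real-analytic boundary. The results of [GS] allow different dimensions, but that part does not extend.

**Theorem B.** *There are a bounded $C^\infty$ strongly pseudoconvex domain $\Omega\subset\mathbb C^2$ and a smooth map from the unit disc to $\Omega$ which is an isometry for both distances and is neither holomorphic nor antiholomorphic.*

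We start from the idea of Nikolov [N], which goes back to Huang [H]. Near a strongly pseudoconvex point one replaces the domain by a strongly convex model. Complex geodesics of the model that stay near the point are then exact geodesics of the domain. We use them to show that $f$ is holomorphic or antiholomorphic on some open set (§§2–4). A unique continuation theorem then spreads this over $D$ (§5). Case (c) needs two further estimates (§6).

**Notation.** $\Delta$ is the unit disc, $\mathbb B$ the unit ball, and $\delta_G$ the distance to $\partial G$. The symbol $d_G$ stands for $k_G$ throughout or for $c_G$ throughout. The *conjugate* of a disc $\varphi$ is $\zeta\mapsto\varphi(\bar\zeta)$. Constants $c,C>0$ may change from line to line. In §§2–4 and §6 we assume $n\ge2$.

## 2. Convex models

On a bounded convex domain, Lempert's theorem gives $k=c$ and $\kappa=\gamma$. Moreover, through two points, or through a point in a given direction, there passes a complex geodesic $\varphi$, that is, a holomorphic isometry of $\Delta$. It has a holomorphic left inverse $\pi$ with values in $\Delta$. See [JP, Ch. 11].

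Let $M$ be a bounded $C^2$ strongly convex domain and fix $o\in M$. We need four standard facts.

**(M1)** *The map $\pi$ has no holomorphic right inverse other than $\varphi$.*

Indeed, two right inverses and their mean are all proper, so strict convexity makes their radial limits agree almost everywhere. It follows that complex geodesics are unique up to parametrization. Also, if $k_M(z,x)+k_M(x,w)=k_M(z,w)$, then $x$ lies on the complex geodesic through $z$ and $w$. This is because $\pi$ preserves $k_M(z,x)$, so the geodesic through $z$ and $x$, suitably parametrized, is a right inverse of $\pi$.

**(M2)** *We have $\kappa_M(z;v)\ge c|v|\delta_M(z)^{-1/2}$ and $|k_M(o,z)+\frac12\log\delta_M(z)|\le C$* [JP, Ch. 19].

Hence Kobayashi balls of fixed radius have Euclidean diameter tending to $0$ as the centre tends to $\partial M$. Also, complex geodesics with $\varphi(0)$ in a compact set satisfy $|\varphi'(\zeta)|\le C(1-|\zeta|)^{-1/2}$, so they are equicontinuous on $\overline\Delta$. By uniqueness, they depend continuously on their defining data, *uniformly on $\overline\Delta$*. For $|v|=1$, let $\varphi_{z,v}$ be the geodesic with $\varphi(0)=z$ and $\varphi'(0)\in\mathbb R_{>0}v$.

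**(M3)** *Given $C_0,\varepsilon>0$, some compact $K\subset M$ meets every curve $\sigma:[0,b]\to M$ of Euclidean diameter at least $\varepsilon$ such that*
$$|s-t|-C_0\le k_M(\sigma(s),\sigma(t))\le|s-t|.$$

This is visibility, as in [BZ]. Let $\delta_M\circ\sigma$ attain its maximum $\delta_0$ at $t_0$. By (M2), $\delta_M(\sigma(t))\le\min(\delta_0,Ce^{-|t-t_0|})$ and $|\sigma'|\le C\delta_M(\sigma)^{1/2}$ almost everywhere. So the Euclidean length of $\sigma$ tends to $0$ with $\delta_0$.

**(M4)** *If $z_j\to\partial M$, there are injective holomorphic maps $T_j:M\to\mathbb B$ with $T_j(z_j)=0$ and $T_j(M)\supset R_j\mathbb B$, where $R_j\to1$* [DGZ].

In particular, $k_M(x_j,y_j)-k_{\mathbb B}(T_jx_j,T_jy_j)\to0$ whenever $x_j,y_j$ stay at bounded Kobayashi distance from $z_j$.

**Definition.** A boundary point $q$ of a bounded domain $\Omega$ is *convexifiable* if there are a neighbourhood $U$ of $q$, a domain $M$ as above, and a holomorphic map $\Phi:\Omega\cup U\to\mathbb C^n$, injective on $U$, such that
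$$\Phi(\Omega)\subset M,\qquad \Phi(\Omega\cap U)=M\cap\Phi(U).$$

This is an open condition on $q$. It holds at every boundary point of a $C^2$ strongly pseudoconvex domain [F, Prop. 1]. It also holds at every strongly pseudoconvex point of a smoothly bounded pseudoconvex domain [H, Lemma 5]. See also the proof of [N, Prop. 2].

We identify $U$ with $\Phi(U)$ and shrink it to a ball centred at $q$. Let $V$ be a smaller concentric ball. We have $k_M=c_M\le c_\Omega\le k_\Omega\le k_{M\cap U}$ on $M\cap U$. Nikolov's localization theorem [N, Prop. 3] implies $k_{M\cap U}(z,w)\le k_M(z,w)+C|z-w|$ on $M\cap\overline V$. Therefore
$$k_M(z,w)\le d_\Omega(z,w)\le k_M(z,w)+C|z-w|,\qquad z,w\in M\cap\overline V.\tag{1}$$
A complex geodesic of $M$ contained in $V$ is a holomorphic disc in $\Omega$. It is therefore a $d_\Omega$-isometry, and $d_\Omega=k_M$ on its image.

**Lemma 1.** *Every bounded $C^2$ domain $\Omega$ has a convexifiable point.*

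*Proof.* Assume $0\in\Omega$. Let $q$ be a point of $\overline\Omega$ farthest from $0$, and put $R=|q|$, $\nu=q/R$. The boundary is strongly convex near $q$, and $q$ is the only maximizer of $\operatorname{Re}\langle\cdot,\nu\rangle$ on $\overline\Omega$. Hence the support function $h(\xi)=\max_{x\in\overline\Omega}\operatorname{Re}\langle x,\xi\rangle$ is $C^2$ on a conic neighbourhood $W$ of $\nu$, with Hessian positive definite on the real hyperplane $\xi^\perp$.

Put $h_1(\xi)=(2R-\varepsilon)|\xi|-\operatorname{Re}\langle q,\xi\rangle$. For small $\varepsilon>0$ we have $h_1>h$ on the unit vectors outside $W$, while $h_1(\nu)<h(\nu)$. Let $m\ge\max$ be a smooth, convex, nondecreasing, $1$-homogeneous function on $(0,\infty)^2$ which equals $\max$ outside a sufficiently thin cone about the diagonal.

Then $m(h,h_1)$ is $C^2$ away from $0$, has positive definite Hessian on $\xi^\perp$, dominates $h$, and equals $h$ near $\nu$. It is the support function of a $C^2$ strongly convex domain $M\supset\Omega$ which coincides with $\Omega$ near $q$. Take $\Phi=\mathrm{id}$. ∎

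For $C^3$ boundaries, Huang [H] showed that geodesics in nearly tangential directions are small. The following topological argument needs only $C^2$.

**Lemma 2.** *If $z_j\to q\in\partial M$, there are unit vectors $v_j$ such that $\varphi_{z_j,v_j}\to q$ uniformly.*

*Proof.* By (M3), applied to radii, it suffices to show the following. Given a compact $K\subset M$, through each $z$ close enough to $\partial M$ there is a complex geodesic missing $K$.

Choose $0\le\eta\in C_c(M)$ positive on $K$. The map
$$S^{2n-1}\ni v\longmapsto\int_\Delta\zeta\,\eta(\varphi_{z,v}(\zeta))\,dA(\zeta)\in\mathbb C$$
is continuous and odd. By the Borsuk–Ulam theorem it vanishes at some $v$. The set $\{\eta\circ\varphi_{z,v}>0\}$ has uniformly bounded hyperbolic diameter, and its distance from $0$ is at least $k_M(z,\operatorname{supp}\eta)$. For $z$ near $\partial M$ it therefore lies in an open half-plane bounded by a line through $0$. Since the integral vanishes, the set is empty. ∎

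## 3. Small isometric discs

Fix $\Omega,q,\Phi,M,U,V$ as above. Call a $1$-Lipschitz map $\chi:(\Delta,k_\Delta)\to(M,k_M)$ *admissible* if
$$k_M(\chi(a),\chi(b))\ge k_\Delta(a,b)-C|\chi(a)-\chi(b)|,\qquad a,b\in E,\tag{2}$$
for every connected set $E\ni0$ with $\chi(E)\subset\overline V$. Here $C$ is the constant in (1).

Complex geodesics of $M$ are admissible. So is $\chi=\Phi\circ\psi$ whenever $\psi:\Delta\to\Omega$ is a $d_\Omega$-isometry with $\psi(0)\in V$. Indeed, for $E$ as above, the set $E\cap\psi^{-1}(U)=E\cap\psi^{-1}(\overline V)$ is nonempty, open and closed in $E$. So $\psi=\chi$ on $E$, and (1) applies.

**Lemma 3.** *Let $z_j\to x\in\partial M\cap V$, with $T_j$ as in (M4). If $\chi_j$ are admissible and $k_M(z_j,\chi_j(0))$ is bounded, then a subsequence of $T_j\chi_j$ converges locally uniformly to a complex geodesic of $\mathbb B$ or to the conjugate of one.*

*Proof.* By (M2), $\chi_j\to x$ locally uniformly. By (2), (M4) and Arzelà–Ascoli, a subsequence of $T_j\chi_j$ converges to an isometry $\Delta\to\mathbb B$. Its image is a totally geodesic surface of curvature $-4$ in complex hyperbolic space. The only real $2$-planes of that sectional curvature are the complex lines. ∎

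Call $\chi$ *centred* if $k_M(o,\chi(0))\le1+\inf_\Delta k_M(o,\chi)$. Any disc can be centred by an automorphism of $\Delta$.

**Lemma 4.** *Let $\chi_j,\varphi_j$ be admissible, with $\chi_j$ centred and $\chi_j\to q$ uniformly. Suppose that*
$$\varphi_j(0)=\chi_j(a_j),\qquad\varphi_j(b_j')=\chi_j(b_j),\qquad k_\Delta(a_j,b_j)\ge1,$$
*where $a_j,b_j,b'_j$ stay in a compact subset of $\Delta$. Then $\varphi_j\to q$ uniformly.*

*Proof.* Suppose not. Along a subsequence, some radius $\sigma_j(t)=\varphi_j(e^{i\theta_j}\tanh t)$ reaches a fixed small distance from $q$. Stop it when this first happens, so that it lies in $V$. By (2) and (M3) it meets a fixed compact set at a time $s_j$, and $s_j\to\infty$.

Fix $\tau>0$. Since $s_j\le k_M(\sigma_j(0),\sigma_j(s_j))+C$, for large $j$ we get
$$k_M(o,\sigma_j(\tau))\le C+s_j-\tau\le k_M(o,\chi_j(0))+C'-\tau,$$
with $C'$ independent of $\tau$.

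Apply Lemma 3 to both sequences, with $z_j=\chi_j(0)$. The two limit discs share two distinct points, so they have the same image. Hence, along a subsequence, the $k_M$-distance from $\sigma_j(\tau)$ to $\chi_j(\Delta)$ tends to $0$. For $\tau>C'+1$ this contradicts the centring of $\chi_j$. ∎

**Proposition 5.** *There is a neighbourhood $V_0\subset V$ of $q$ such that every $d_\Omega$-isometry $\psi:\Delta\to\Omega$ with image in $V_0$ is a complex geodesic of $M$ or the conjugate of one.*

*Proof.* We may assume that $\psi$ is centred. Let $B(r)$ be the hyperbolic disc of radius $r$ about $0$. By Lemma 4, we can choose $V_0$ so small that the following holds for every such $\psi$. Whenever $a,b\in\partial B(2)$ and $k_\Delta(a,b)\ge1$, the complex geodesic of $M$ through $\psi(a),\psi(b)$ has closure in $V$. For such pairs,
$$k_M(\psi(a),\psi(b))=d_\Omega(\psi(a),\psi(b))=k_\Delta(a,b).$$

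*Step 1: lines go into complex geodesics.* Since $\psi$ is $1$-Lipschitz into $M$, it is a $k_M$-isometry on each chord of $B(2)$ meeting $B(1)$. Write such a chord as $A(I)$, with $A\in\operatorname{Aut}\Delta$ and $I\subset(-1,1)$ an interval. By (M1),
$$\psi\circ A=\varphi_A\quad\text{on }I\tag{3}$$
for a complex geodesic $\varphi_A$ with closure in $V$.

For diameters this reads $\psi(re^{i\theta})=\varphi_\theta(r)$. We claim that this identity holds for all $r\in[0,1)$. Suppose it holds on $[0,r_0]$, with $r_0>0$. For $r$ slightly larger than $r_0$, the geodesic through $\psi(0)$ and $\psi(re^{i\theta})$ is uniformly close to $\varphi_\theta$, hence lies in $V$. As before, $\psi$ maps $[0,re^{i\theta}]$ isometrically into that geodesic, which must then be $\varphi_\theta$. The claim follows by continuity.

*Step 2: extension to the bidisc.* The use of the Klein model and of the bidisc follows an idea of Antonakoudis [A]; see also [E1].

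Let $(x,y)$ be Klein coordinates on $\Delta$. Horizontal lines are hyperbolic lines. So near $0$, (3) gives $\psi(x,y)=\varphi_{A_y}(s(x,y))$, where $A_y$ is a hyperbolic translation along the imaginary axis, $s$ is real-analytic and $s(0,0)=0$. Thus $\psi(\cdot,y)$ extends holomorphically, with a uniform bound, to a complex neighbourhood of $0$ independent of small $y$. The same holds for $\psi(x,\cdot)$. By Bernstein's theorem on separate analyticity [Si], these two properties imply that $\psi$ is real-analytic near $0$.

Write $\psi(\zeta)=\sum_m P_m(\zeta,\bar\zeta)$ near $0$, with $P_m$ a homogeneous polynomial map of degree $m$. Then
$$\varphi_\theta(\lambda)=\sum_m\lambda^mP_m(e^{i\theta},e^{-i\theta}).$$
By Cauchy's estimates and homogeneity, $|P_m|\le\sup_{z\in M}|z|$ on the unit torus. So $\Psi=\sum P_m$ is holomorphic on $\Delta^2$, and $\Psi(\lambda e^{i\theta},\lambda e^{-i\theta})=\varphi_\theta(\lambda)$. It maps each torus $|z|=|w|=r$ into $M$, so $\Psi(\Delta^2)\subset M$ by convexity. By Step 1,
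$$\psi(\zeta)=\Psi(\zeta,\bar\zeta)\qquad\text{for all }\zeta\in\Delta.$$

*Step 3: $\Psi$ depends on only one variable.* Let $\pi$ be a left inverse of the geodesic $\varphi(\zeta)=\Psi(\zeta,\zeta)$, and put $G=\pi\circ\Psi$. Then $G(\zeta,\zeta)=\zeta$. On the diagonal we have $G_z+G_w=1$, while $|G_z|+|G_w|\le1$ by the Schwarz lemma. So the holomorphic function $G_z(\zeta,\zeta)$ takes values in $[0,1]$. It is therefore a constant $t$.

Let $r_j\uparrow1$ and $A_j(\zeta)=(\zeta+r_j)/(1+r_j\zeta)$. Take $T_j$ as in (M4) at the points $\varphi(r_j)\to\varphi(1)\in V$. Put
$$\Psi_j(z,w)=T_j\Psi(A_jz,A_jw),\qquad \pi_j=A_j^{-1}\pi T_j^{-1}:R_j\mathbb B\to\Delta.$$
Along a subsequence, $\Psi_j\to\Psi_\infty$ and $\pi_j\to\pi_\infty$. The partial derivatives of $\pi_\infty\Psi_\infty$ at $0$ are $t$ and $1-t$. Since $\Psi_j(\zeta,\bar\zeta)=T_j\psi(A_j\zeta)$, Lemma 3 shows that $\Psi_\infty(\zeta,\bar\zeta)$ is holomorphic or antiholomorphic. So one partial derivative of $\Psi_\infty$ vanishes at $0$, and $t\in\{0,1\}$.

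If $t=1$, each $G(\cdot,w)$ fixes $w$ with derivative $1$, so it is the identity. By (M1), $\Psi(\cdot,w)=\varphi$ for all $w$, and hence $\psi=\varphi$. If $t=0$, the same argument gives $\psi(\zeta)=\varphi(\bar\zeta)$. ∎

## 4. Holomorphy on an open set

**Proposition 6.** *Let $f:(D,d_D)\to(\Omega,d_\Omega)$ be an isometric $C^1$ diffeomorphism of bounded domains, and let $q\in\partial\Omega$ be convexifiable. Suppose that either*

1. *$f(z_j)\to q$ for a sequence $z_j$ tending to a convexifiable point $p\in\partial D$, or*
2. *$D$ is convex.*

*Then $f$ is holomorphic or antiholomorphic on a nonempty open set.*

*Proof.* It suffices to show, for $f$ or for $f^{-1}$, that $df_z(iv)=\pm i\,df_z(v)$ on a nonempty open set of pairs $(z,v)$. The sign is then locally constant, and the identity extends to all $v$ by real linearity.

*Case 1.* Apply Lemma 2 in the model at $p$. This gives open sets $O_j\ni(z_j,v_j)$ with the following property. For any choice of $(z'_j,v'_j)\in O_j$, the geodesics $\varphi_j=\varphi_{z'_j,v'_j}$ tend uniformly to $p$, and $f(z'_j)\to q$.

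For large $j$, $\varphi_j$ is a $d_D$-isometry, so $f\varphi_j$ is a $d_\Omega$-isometry. The images of $f\varphi_j$ eventually avoid each compact subset of $\Omega$. By (1) and (M3), applied to radii stopped at a small distance from $q$, we get $f\varphi_j\to q$ uniformly.

The choices were arbitrary. So for some $j$, all the discs $f\varphi_{z,v}$ with $(z,v)\in O_j$ are isometric and lie in $V_0$. By Proposition 5 they are holomorphic or antiholomorphic, which gives the required identity.

*Case 2.* By Lemma 2 there are complex geodesics of the model at $q$ tending uniformly to $q$. Reparametrize each so that $k_M(o,\cdot)$ is minimal at $0$. Small uniform perturbations are still centred. We obtain nonempty open sets $O_j$ such that the geodesics $\chi=\varphi_{w,v}$, $(w,v)\in O_j$, are centred and tend uniformly to $q$ as $j\to\infty$.

Put $b=\tanh1$. For each such $\chi$, with $j$ large, take a complex geodesic $\varphi$ of $D$ with $\varphi(0)=f^{-1}\chi(0)$ and $\varphi(b)=f^{-1}\chi(b)$. By Lemma 4, applied to $\chi$ and $\Phi f\varphi$, all the discs $f\varphi$ lie in $V_0$ once $j$ is large. By Proposition 5 and (M1), $f\varphi$ is $\chi$ or its conjugate. So $f^{-1}\chi$ is holomorphic or antiholomorphic. ∎

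## 5. Unique continuation

**Proposition 7.** *Let $f:D\to\Omega$ be a $C^1$ diffeomorphism of domains in $\mathbb C^n$ which is a Riemannian isometry between Hermitian metrics $h$ on $D$ and $h'$ on $\Omega$. Suppose $h$ is locally Lipschitz. If $f$ is holomorphic on a nonempty open set, then $f$ is holomorphic.*

*Proof.* It suffices to show that the interior of $\{\bar\partial f=0\}$ is closed in $D$. At a point of its closure, $df$ is complex linear. After affine changes of coordinates, the point is $0$, with $f(0)=0$, $h(0)=I$ and $df_0=I$. We work near $0$.

The complex-bilinear dual of a Hermitian metric vanishes on pairs of $(1,0)$-forms. Hence
$$\sum_{i,j}h^{i\bar j}\,(\partial_if_a\,\bar\partial_jf_b+\partial_if_b\,\bar\partial_jf_a)=0\qquad\text{for all }a,b.\tag{4}$$

*Step 1: $f\in W^{2,2}$ near $0$.* Let $u=(f(\cdot+e)-f)/|e|$ for small $e\ne0$. These maps are uniformly bounded. Subtract (4) at $z$ from (4) at $z+e$. Since $h$ is Lipschitz and $df$ is continuous, for any $\varepsilon>0$ we obtain, on a small ball and for small $e$,
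$$|\bar\partial_au_b+\bar\partial_bu_a|\le\varepsilon|\nabla u|+C.$$
For compactly supported $v\in C^1$, integration by parts gives
$$\sum_{a,b}\int|\bar\partial_av_b+\bar\partial_bv_a|^2=2\sum_{a,b}\int|\bar\partial_av_b|^2+2\int\Big|\sum_a\partial_av_a\Big|^2\ge\frac12\int|\nabla v|^2.$$
Take $v=\eta u$ with a cutoff $\eta$, and absorb the $\varepsilon$-term. This bounds $\int\eta^2|\nabla u|^2$ independently of $e$, as required.

*Step 2: a differential inequality.* Define $\mu$ by $\bar\partial_jf=\sum_k\mu_j^k\partial_kf$. It is continuous and of class $W^{1,2}$. The vector fields $Z_j=\bar\partial_j-\sum_k\mu_j^k\partial_k$ annihilate $f$. In the identity $Z_mZ_jf-Z_jZ_mf=0$ the second derivatives of $f$ cancel, leaving
$$Z_m\mu_j^k=Z_j\mu_m^k\quad\text{a.e.}\tag{5}$$

By (4), $\sum_jh^{i\bar j}\mu_j^k$ is skew in $(i,k)$. Equivalently, $\alpha_{jl}=\sum_kh_{k\bar l}\mu_j^k$ is skew in $(j,l)$. So $S_{mjl}=Z_m\alpha_{jl}$ is skew in its last two indices. By (5) and the Lipschitz bound on $h$, it is symmetric in its first two indices up to $O(|\alpha|)$. Modulo $O(|\alpha|)$, the usual braid argument gives
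$$S_{mjl}\equiv S_{jml}=-S_{jlm}\equiv-S_{ljm}=S_{lmj}\equiv S_{mlj}=-S_{mjl}.$$
Thus $|Z_m\alpha|\le C|\alpha|$. The fields $f_*Z_m$ form a continuous frame of $(0,1)$-vectors. Therefore $\beta=\alpha\circ f^{-1}\in C^0\cap W^{1,2}$ satisfies
$$|\bar\partial\beta|\le C|\beta|$$
on a polydisc about $0$, and it vanishes on a nonempty open subset.

In one variable, a vector-valued $W^{1,2}$ solution of this inequality is locally an invertible continuous matrix times a holomorphic vector (Carleman's similarity principle). So it vanishes identically on a disc if it vanishes on an open subset. Apply this on almost every coordinate slice, one coordinate at a time, and use continuity. We get $\beta=0$ on the polydisc. Hence $\mu=0$ near $0$. ∎

To apply the proposition we need regularity of the invariant metrics. Let $\hat\kappa_G$ be the Kobayashi–Busemann metric, the largest norm below $\kappa_G$ on each tangent space. The next lemma uses a known argument; compare [NPT].

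**Lemma 8.** *Suppose a bounded domain $G$ carries a plurisubharmonic function $u$ with $-C\delta_G^\alpha\le u<0$, where $0<\alpha\le1$. Then $\hat\kappa_G$ is locally $C^{0,\alpha}$.*

*Proof.* Let $\varphi:\Delta\to G$ be holomorphic with $z=\varphi(0)$ in a given compact set. By Cauchy's estimates, $u\circ\varphi\le-c$ on a fixed disc about $0$. Comparison with a multiple of $\log|\zeta|$ gives $u(\varphi(\zeta))\le-c(1-|\zeta|)$. Hence $\delta_G(\varphi(\zeta))\ge c(1-|\zeta|)^{1/\alpha}$.

For $z'$ near $z$ and $s=C|z-z'|^\alpha$, the disc $\varphi((1-s)\zeta)+z'-z$ therefore lies in $G$. So $(1-s)\kappa_G(z';\cdot)\le\kappa_G(z;\cdot)$. The same inequality follows for $\hat\kappa_G$, and $z,z'$ can be interchanged. ∎

## 6. Two estimates on domains of finite type

Let $D$ be as in (c), let $\rho$ be a smooth defining function, and put $r=-\rho$. The first lemma sums Catlin's weights over dyadic scales, a device familiar from work of Sibony and Straube.

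**Lemma 9.** *There are $a,\eta>0$ and negative plurisubharmonic functions $u,w$ on $D$ such that:*

* *$-u$ is comparable to $r$, and $-u=r(1+O(r^a))$ near $\partial D$;*
* *$w\ge-Cr^a$, and $w-\eta|z|^2$ is plurisubharmonic.*

*Proof.* We work near $\partial D$. All Levi forms $\mathcal L$ and differentials $\partial$ are evaluated on an arbitrary unit vector.

By Catlin's theorem [Ca, Thm. 9.2], there is $a\in(0,\frac14)$ such that for all large $k$ there is a smooth function $\lambda_k$ on $\{0<r<2^{2-k}\}$ with
$$0\le\lambda_k\le1,\qquad\mathcal L\lambda_k\ge2^{4ak}.$$
(Catlin's local weights $\lambda^{(i)}$ are patched by forming $\sum\theta_i^2e^{\lambda^{(i)}}$ with fixed cutoffs $\theta_i$, rescaling, and decreasing $a$.)

Put $N=|\partial\rho|/r$. Pseudoconvexity gives $\mathcal L\rho\ge-C_1(r+|\partial\rho|)$, so
$$P:=\mathcal L\rho/r+C_1(1+N)\ge0.$$
Take $\chi\in C_c^\infty((\frac14,4))$ with $0\le\chi\le1$ and $\chi=1$ on $[\frac12,2]$. Set $\chi_k=\chi(2^kr)$ and, summing over large $k$,
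$$\psi_0=\sum_k2^{-2ak}\chi_k^2e^{\lambda_k},\qquad\psi_1=-\log r+r^a,\qquad S=\sum_k\chi_k^2|\partial\lambda_k|^2.$$
At each point at most four terms are nonzero, and $2^{-k}$ is comparable to $r$ for these terms. At least one $\chi_k$ equals $1$. We also have $|\partial(\chi_k^2)|\le C\chi_kN$ and $|\mathcal L(\chi_k^2)|\le C(N^2+P+1)$. The Cauchy–Schwarz inequality then gives
$$|\partial\psi_0|\le Cr^{2a}(N+\sqrt S),\qquad
\mathcal L\psi_0\ge c\,(r^{-2a}+r^{2a}S)-Cr^{2a}(N^2+P+1).$$
Direct differentiation gives $|\partial\psi_1|\le N$ and
$$\mathcal L\psi_1-|\partial\psi_1|^2=(1-ar^a)\frac{\mathcal L\rho}r+\big(a(1+a)r^a-a^2r^{2a}\big)N^2\ge\frac P2-C(1+N)+ar^aN^2.$$
Let $\psi=\psi_0+\psi_1$. Add these estimates and subtract $|\partial\psi_0|^2+2N|\partial\psi_0|$, using
$$CN\le\tfrac a2r^aN^2+C'r^{-a},\qquad Cr^{2a}N\sqrt S\le\tfrac c2r^{2a}S+C'r^{2a}N^2.$$
For small $r$ all negative terms are absorbed, and
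$$\mathcal L\psi-|\partial\psi|^2\ge\tfrac c2r^{-2a}.$$
Also $e^{-\psi}=r(1+O(r^a))$. So near $\partial D$ the function $u=-e^{-\psi}$ is plurisubharmonic, and $w=-e^{-a\psi}$ satisfies $\mathcal Lw\ge1$. Extend them to $D$ by taking maxima with $-c'$ and $\eta|z|^2-c'$ respectively, where $0<\eta\ll c'\ll1$. ∎

Kobayashi completeness of finite type domains was recently proved in [KC]. We need the following quantitative form, and we give a full proof. It matters below that the coefficient exceeds $1$.

**Lemma 10.** *For fixed $z_0\in D$ and $z$ near $\partial D$,*
$$k_D(z_0,z)\ge2\log\log\frac1{\delta_D(z)}-C.$$

*Proof.* Consider any sequence of holomorphic discs $\varphi:\Delta\to D$ with $\delta:=r(\varphi(0))\to0$; we omit the index. We show that, along a subsequence,
$$|\nabla(r\circ\varphi)(0)|=o\big(\delta\log(1/\delta)\big).\tag{6}$$
This implies $|d(\log\log\frac1r)(v)|\le\frac12\kappa_D(z;v)$ near $\partial D$, and the lemma follows by integration.

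*Polynomial approximation.* The sub-mean value inequality for $w\circ\varphi-\eta|\varphi-\varphi(0)|^2$ gives $\|\varphi-\varphi(0)\|^2_{H^2}\le C\delta^a$. So $|\varphi-\varphi(0)|\le C\delta^{a/2}$ on $E=\{|\zeta|\le\frac12\}$.

Fix an integer $\nu\ge4/a$, and let $Q$ be the Taylor polynomial of $r$ of degree $\nu$ at $\varphi(0)$. Let $\varphi_m$ be the Taylor polynomial of $\varphi$ of degree $m=\lceil3\log(1/\delta)\rceil$. Then $p=\delta^{-1}Q\circ\varphi_m$ is a real polynomial on $\mathbb R^2$ of degree at most $\ell=\nu m$, and
$$|p-\delta^{-1}r\circ\varphi|\le C\delta\ \text{ on }E,\qquad\nabla p(0)=\delta^{-1}\nabla(r\circ\varphi)(0).$$
We must show that $|\nabla p(0)|=o(\ell)$.

*Rescaling.* The function $s=-\delta^{-1}u\circ\varphi$ is positive and superharmonic, with $s(0)\to1$. Since $|p|\le C(s+\delta)$ on $E$,
$$\int_{|\zeta|<t}|p|\,dA\le Ct^2,\qquad0<t\le\tfrac12.\tag{7}$$
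By Markov's inequality $\sup_E|\nabla p|\le C\ell^2\sup_E|p|$, we have $|p|\ge\frac12\sup_E|p|$ on a subset of $E$ of area at least $c\ell^{-4}$. So $\sup_E|p|\le C\ell^4$. Thus $r\circ\varphi\le C\delta\ell^4$ on $E$, and Lemma 9 gives
$$\sup_E|p-s|\le C\delta+C\ell^4(\delta\ell^4)^a\to0.$$
A subsequence of $s(\xi/\ell)$ converges in $L^1_{\rm loc}(\mathbb C)$ to a nonnegative superharmonic function. By Liouville's theorem the limit is a constant $c_0$. Hence $p(\xi/\ell)\to c_0$ in $L^1_{\rm loc}(\mathbb C)$.

*The gradient.* The function $T(\theta)=p(\frac14\sin\theta_1,\frac14\sin\theta_2)-c_0$ is a trigonometric polynomial of degree at most $\ell$. Fix $\omega\in C_c^\infty(\mathbb R^2)$ equal to $1$ on $[-1,1]^2$. Then $T=K*T$, where
$$K(\theta)=(2\pi)^{-2}\sum_{k\in\mathbb Z^2}\omega(k/\ell)e^{ik\cdot\theta}.$$
Poisson summation gives $|\nabla K(\theta)|\le C\ell^3(1+\ell|\theta|)^{-8}$ on $[-\pi,\pi]^2$. The region $|\theta|>1$ therefore contributes $O(\ell^{-1})$ to $\nabla T(0)$. Changing variables in the remaining region,
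$$\frac{|\nabla p(0)|}\ell\le C\int_{|\xi|\le\ell/4}\frac{|p(\xi/\ell)-c_0|}{(1+|\xi|)^8}\,dA(\xi)+O(\ell^{-2}).$$
By (7) the tails of this integral are uniformly small. So it tends to $0$, which proves (6). ∎

## 7. Proof of Theorem A

Put $F_G=\hat\kappa_G$ if $d=k$, and $F_G=\gamma_G$ if $d=c$. On a bounded domain, $d_G$ induces the usual topology, and its associated length metric is the integrated form of $F_G$ [JP, Chs. 2–3].

**Surjectivity.** The space $(D,d_D)$ is complete. This is classical in cases (a) and (b), and follows from Lemma 10 in case (c). So $f(D)$ is closed in $\Omega$. It is open by invariance of domain. Hence $f$ is a homeomorphism onto $\Omega$, and it preserves the length metrics.

**Regularity.** On every bounded domain, $\gamma$ is locally Lipschitz by Cauchy's estimates. The metric $\hat\kappa_D$ is also locally Lipschitz. In case (a), apply Lemma 8 to a plurisubharmonic defining function. In case (b), $\hat\kappa_D=\gamma_D$. In case (c), use Lemmas 8 and 9.

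If $d=k$, then $\Omega$ is Kobayashi complete, hence pseudoconvex. By Diederich–Fornæss [DF], every bounded $C^2$ pseudoconvex domain satisfies the hypothesis of Lemma 8 for some $\alpha>0$. So in all cases $F_D$ is locally Lipschitz and $F_\Omega$ is locally Hölder.

We now use two results of Matveev and Troyanov [MT, Thms. A, B], neither of which requires strict convexity of the norms:

* A distance-preserving bijection between locally Hölder Finsler metrics is a $C^1$ diffeomorphism preserving those metrics.
* The Binet–Legendre Riemannian metric of a locally $C^{0,\alpha}$ Finsler metric, $0<\alpha\le1$, is locally $C^{0,\alpha}$.

The Binet–Legendre inner product of a norm is preserved by real-linear isometries of norms. Multiplication by $i$ is such an isometry, so the Binet–Legendre metrics of $F_D$ and $F_\Omega$ are Hermitian. The map $f$ is a $C^1$ isometry between them, and the one on $D$ is locally Lipschitz.

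If $n=1$, then $f$ is conformal or anticonformal, and we are done. Let $n\ge2$. By Proposition 7, applied to $f$ or $\bar f$, it remains only to verify a hypothesis of Proposition 6.

**Matching boundary points.** Let $q\in\partial\Omega$ be convexifiable (Lemma 1), with $M$ and $V$ as in §2. Case (b) is immediate. Otherwise choose $z_j\in D$ with $f(z_j)\to q$. Then $\delta_j=\delta_D(z_j)\to0$. In case (a), every limit point of $(z_j)$ is convexifiable, and we are done.

In case (c), strongly pseudoconvex points are dense in $\partial D$. Otherwise the Levi form would have constant non-maximal rank on an open set, which would be foliated by complex manifolds, contradicting finite type.

Choose a strongly pseudoconvex point $p_j$ within $\delta_j^2$ of the boundary point nearest to $z_j$. Put $\sigma_j(s)=p_j+s(z_j-p_j)$ for $0<s\le1$. For large $j$ this segment lies in $D$, and
$$\tfrac12s\delta_j\le\delta_D(\sigma_j(s))\le2s\delta_j,\qquad F_D(\sigma_j;\sigma_j')\le4/s.$$
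For $z$ near $\partial D$ with $f(z)\in V$, we combine (1), (M2) and Lemma 10 to get
$$\delta_M(f(z))^{1/2}\le Ce^{-k_\Omega(f(z_0),f(z))}=Ce^{-k_D(z_0,z)}\le C\Big(\log\frac1{\delta_D(z)}\Big)^{-2}.$$
Also $F_\Omega\ge\kappa_M$ on $M\cap V$. Follow the curve $f\sigma_j$ from $s=1$ towards $s=0$. By (M2), as long as it stays in $V$ its Euclidean length is at most
$$C\int_0^1\Big(\log\frac1{2s\delta_j}\Big)^{-2}\frac{ds}s=\frac C{\log(1/(2\delta_j))}\longrightarrow0.$$
So for a fixed large $j$ the curve never leaves $V$, and it converges as $s\to0$ to a point $q'\in\partial\Omega\cap V$. Both $p_j$ and $q'$ are convexifiable, so Proposition 6 applies to this pair. ∎

## 8. Proof of Theorem B

Let $\chi$ be smooth and convex on $[0,\infty)$, zero on $[0,1]$ and positive on $(1,\infty)$. Put
$$\rho_\varepsilon(z,w)=|z|^2-1+\chi(|w|^2)+\varepsilon|w-z^3\bar w|^2,\qquad\Omega=\{\rho_\varepsilon<0\}\subset\Delta\times\mathbb C.$$
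The domain $\{\rho_0<0\}$ is bounded and convex, it contains $\Omega$, and $d\rho_0\ne0$ on its boundary. So for small $\varepsilon>0$, $\Omega$ is a bounded domain with smooth boundary.

Since $\partial_w\partial_{\bar w}|w-z^3\bar w|^2=1+|z|^6$, the Levi form of $\rho_\varepsilon$ on $\{\rho_0\le0\}$ is at least
$$|X_1|^2+\varepsilon\big(|X_2|^2-C|X_1||X_2|-C|X_1|^2\big).$$
This is positive definite for small $\varepsilon$, so $\Omega$ is strongly pseudoconvex.

Consider the polynomials
$$s_{a,b}(z)=a+bz+\bar bz^2+\bar az^3.$$
On the unit circle, $s_{a,b}=z^3\overline{s_{a,b}}$. So for $|a|+|b|\le\frac12$ we have $|s_{a,b}|\le1$ and $|s_{a,b}-z^3\overline{s_{a,b}}|\le C(1-|z|^2)$ on $\Delta$. For small $\varepsilon$, the graphs of all these polynomials over $\Delta$ therefore lie in $\Omega$.

For each $z_0\in\Delta$, the real-linear map $(a,b)\mapsto(s_{a,b}(z_0),s_{a,b}'(z_0))$ is an isomorphism of $\mathbb C^2$. This is clear for $z_0=0$. For $z_0\neq0$, a double zero at $z_0$ forces another at $1/\bar z_0$, which is impossible for a nonzero polynomial of degree at most three. The inverses are uniformly bounded for $|z_0|\le\frac12$.

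Let $g\not\equiv0$ be smooth, supported in $\{|z|<\frac12\}$, with sufficiently small $C^1$ norm. Define
$$f(z)=(z,g(z)).$$
For every $z_0\in\Delta$ and $v\ne0$ there are $a,b$ with $|a|+|b|\le\frac12$ such that $s_{a,b}(z_0)=g(z_0)$ and $s'_{a,b}(z_0)v=dg_{z_0}(v)$. Hence $f(z_0)\in\Omega$ and $\kappa_\Omega(f(z_0);df_{z_0}v)\le\kappa_\Delta(z_0;v)$. Integrating, and using the first coordinate for the lower bound, we obtain
$$k_\Delta(z,z')\le c_\Omega(f(z),f(z'))\le k_\Omega(f(z),f(z'))\le k_\Delta(z,z').$$
So $f$ is an isometry for both distances. Its first component is not antiholomorphic and its second is not holomorphic. ∎
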